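\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\mA}{\mathcal A}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\la}{\lambda}

\title{Log-concavity for toric varieties and flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first refine the Brunn--Minkowski inequality for polytopes with prescribed facet directions: the Hessian of minus the logarithm of the volume is a nonnegative combination of squares of circuits of the facet normals. A dual decomposition holds for the covariance matrix. The same method gives exact inequalities for numbers of lattice points, and shows that every vector partition function is log-concave on each coset of a sublattice of finite index. We then apply these results to Hibi varieties and to toric degenerations of flag varieties. In particular, Okounkov's log-concavity conjecture for tensor product multiplicities, which is false as stated, holds on each coset of a sublattice of finite index for every semisimple Lie algebra.
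\end{abstract}

\maketitle

\section*{Introduction}

A toric degeneration turns the degree of a projective variety into a volume and its Hilbert function into a number of lattice points. Such degenerations of flag and Schubert varieties are constructed in~\cite{GL,Ca,KM}. Feigin and Makhlin~\cite{FM} degenerate Hibi varieties and type A flag varieties further, into unions of toric varieties of marked order polytopes. This paper concerns one of the early motivations for the subject: to explain inequalities between multiplicities by convexity.

Okounkov~\cite{O1} deduced from the Brunn--Minkowski inequality that multiplicities in representations of reductive groups are \emph{asymptotically} log-concave. In~\cite{O2} he conjectured that the Littlewood--Richardson coefficients themselves are log-concave as a function of the three weights. Chindris, Derksen and Weyman~\cite{CDW} disproved this. Several exact inequalities survive in type A and in special directions. They include the Schur positivity theorems of~\cite{LPP,Sp} and the log-concavity of Kostka numbers along roots~\cite{HMMS}.

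The difficulty is that the Brunn--Minkowski inequality fails for lattice points. The discrete versions in~\cite{KL,HKS} round midpoints coordinatewise. This works for order polytopes, but rounding does not preserve the polytopes that compute general multiplicities. We give an argument that applies to arbitrary facet directions and treats both volumes and lattice points.

Let $\mA=(\ell_1,\dots,\ell_m)$ be functionals on $\bR^n$ for which the sets
\[Q(b)=\{x\mid \ell_i(x)\le b_i\text{ for all }i\},\qquad b\in\bR^m,\]
are bounded, and let $V(b)$ be the volume of $Q(b)$. A \emph{circuit} is a nonzero $\gamma\in\bR^m$ of minimal support with $\sum\gamma_i\ell_i=0$. A \emph{line} of $\mA$ is a one-dimensional intersection of kernels of the $\ell_i$. By Brunn--Minkowski, $-\nabla^2\log V$ is a sum of squares. In Section~\ref{volumes} we show that a fixed finite set of squares suffices.

\begin{customthm}{A}[cf. Theorem~\ref{main}]\label{thma}
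Wherever $V$ is positive and smooth,
\[-\nabla^2\log V=\sum_{\text{circuits }\gamma}c_\gamma\,\gamma\otimes\gamma,\qquad c_\gamma\ge0.\]
The covariance matrix of a uniformly random point of $Q(b)$ is a nonnegative combination of the matrices $v\otimes v$, where $v$ spans a line of $\mA$.
\end{customthm}

For a toric variety the first statement refines the Hodge index theorem. For the order polytope of a Hibi variety the second says that the covariance matrix is a nonnegative combination of squares of $0/1$ vectors.

In Section~\ref{lattice} we pass to lattice points. Let $Q\subset\bR^n$ be a rational polyhedron and let $\pi:\bZ^n\to\Lambda$ be a homomorphism of lattices with finite fibers on $Q\cap\bZ^n$. Let $N(b)$ be the size of the fiber over $b$. Vector partition functions have this form, as do the multigraded Hilbert functions of normal toric rings.

\begin{customthm}{B}[cf. Theorem~\ref{main2}]\label{thmb}
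There is an integer $D>0$, depending only on $\pi$ and on the linear parts of the inequalities defining $Q$, with the following property. If $b=\sum t_ib_i$ is a convex combination and all $b_i$ lie in $b+D\Lambda$, then
\[N(b)\ge\prod_iN(b_i)^{t_i}.\]
\end{customthm}

There is no error term, and $b$ need not be large, generic or divisible. We also determine exactly which inequalities $N(b)N(b+v+w)\le N(b+v)N(b+w)$ hold for all polyhedra with given facet directions.

Section~\ref{flags} contains the applications. Let $\fg$ be a complex semisimple Lie algebra with weight lattice $X$, and let $c_{\la\mu}^\nu$ be the multiplicity of $V_\nu$ in $V_\la\otimes V_\mu$.

\begin{customthm}{C}[cf. Theorem~\ref{mainflags}]
There is an integer $D=D(\fg)>0$ such that $(\la,\mu,\nu)\mapsto c_{\la\mu}^\nu$ is log-concave on every coset of $DX^3$. The analogous statements hold for branching to Levi subalgebras and for weight multiplicities of Demazure modules. Moreover, every $V_\la\otimes V_\mu$ embeds into some $V_{\la'}\otimes V_{\mu'}$ where $\la'+\mu'=\la+\mu$ and $\mu'-\la'$ lies in a finite set depending only on $\fg$.
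\end{customthm}

Okounkov's conjecture is the assertion that $D=1$ works in type A, so the congruence condition cannot be dropped. Our $D$ is computable but large, and we do not determine its least value.

The proofs of Theorems~\ref{thma} and~\ref{thmb} begin in the same way. Pairs of points of a polyhedron $Q$ with sum $u$ are parametrized by $Q\cap(u-Q)$, which has the same facet directions up to sign. The inequality for $Q$ thus reduces to the same inequality for smaller polyhedra. This doubling is familiar in analysis from the work of Lieb~\cite{Lb} and from Ball's convolution argument (see~\cite{BCCT}). The form of Theorem~\ref{thma} was suggested by Royen's proof of the Gaussian correlation inequality~\cite{R} and by the branched polymers of~\cite{KW}, although neither is used below.

\section{Preliminaries}\label{preliminaries}

\subsection{Arrangements and circuits}

Fix functionals $\mA=(\ell_1,\dots,\ell_m)$ on $\bR^n$, $n\ge1$. Unless stated otherwise, they span the dual space. An \emph{$\mA$-polyhedron} is a set given by inequalities $a_i\le\ell_i(x)\le b_i$, where infinite bounds are allowed. This class of sets is closed under intersections, translations and the map $x\mapsto-x$. A \emph{flat} is an intersection of some of the kernels of the $\ell_i$; the whole space is also a flat.

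The map $x\mapsto(\ell_1(x),\dots,\ell_m(x))$ identifies $\bR^n$ with a subspace $L\subset\bR^m$. Flats become the intersections of $L$ with coordinate subspaces. A nonzero vector of a subspace of $\bR^m$ is \emph{elementary} if its support is minimal. The elementary vectors of $L$ are the vectors spanning lines of $\mA$, and those of $L^\perp$ are the circuits. If a subspace is intersected with a coordinate subspace, the elementary vectors of the intersection are elementary in the original subspace.

We write $\Pi_W$ for the orthogonal projection onto a subspace $W$, viewed as a symmetric matrix. The following is a classical consequence of the Cauchy--Binet formula.

\begin{lemma}\label{binet}
For every subspace $W\subset\bR^m$ the matrix $\Pi_W$ is a nonnegative combination of matrices $g\otimes g$ with $g$ elementary in $W$.
\end{lemma}
\begin{proof}
Let $k=\dim W>0$ and let $\omega\in\wedge^kW$ have norm $1$. Then
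\[(\Pi_Wx,x)=\sum_{|S|=k-1}(\omega,x\wedge e_S)^2=\sum_{|S|=k-1}(g_S,x)^2,\]
where $g_S\in W$ is, up to sign, the contraction of $\omega$ with $e_S$. The coordinates of $g_S$ indexed by $S$ vanish. If $g_S\ne0$, these $k-1$ coordinates are independent on $W$, so they cut out the line spanned by $g_S$. Hence $g_S$ is elementary.
\end{proof}

\subsection{Lattice points}\label{latticepoints}

Suppose that the $\ell_i$ are rational. Fix a homomorphism $\pi:\bZ^n\to\Lambda=\bZ^r$ and extend it linearly to $\bR^n$. For an $\mA$-polyhedron $Q$ put
\[N_Q(b)=\#\{x\in Q\cap\bZ^n\mid\pi(x)=b\}.\]
We use this notation only when all these numbers are finite. A nonnegative function $N$ is \emph{log-concave} on $\Gamma\subset\Lambda$ if $N(b)\ge\prod N(b_i)^{t_i}$ whenever $b,b_i\in\Gamma$, $t_i>0$, $\sum t_i=1$ and $b=\sum t_ib_i$.

Following Graver~\cite{Gr}, we write $y\sqsubseteq x$ if every $\ell_i(y)$ lies weakly between $0$ and $\ell_i(x)$. If an $\mA$-polyhedron contains $p$ and $p+x$, then it contains $p+y$ for all $y\sqsubseteq x$. We say that a pair $(v,w)\in\Lambda^2$ \emph{splits} if for every $x\in\bZ^n$ with $\pi(x)=v+w$ there is a $y\in\bZ^n$ with $y\sqsubseteq x$ and $\pi(y)=v$.

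\subsection{Polyhedral formulas for multiplicities}

Fix a standard Levi subalgebra $\mathfrak l\subset\fg$ and a Weyl group element $\tau$. We consider the following functions, extended by zero when a highest weight is not dominant:
\begin{enumerate}[label=(\roman*)]
\item $(\la,\mu,\nu)\mapsto c_{\la\mu}^\nu$ on $\Lambda=X^3$;
\item the multiplicity in $V_\la$ of the simple $\mathfrak l$-module with highest weight $\mu$, on $\Lambda=X^2$;
\item the multiplicity of the weight $\mu$ in the Demazure module $V_\tau(\la)$, on $\Lambda=X^2$.
\end{enumerate}

\begin{theorem}[\cite{BZ,L}]\label{cones}
For each of these functions there is a rational polyhedral cone $C\subset\Lambda_\bR\times\bR^k$ such that the value at $b$ is the number of $t\in\bZ^k$ with $(b,t)\in C$.
\end{theorem}

Cases (i) and (ii) are in~\cite[Section 2]{BZ}. In case (iii) the cone is the weighted string cone of~\cite{L}, which defines the toric degeneration of the Schubert variety in~\cite{Ca}.

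\section{Log-concavity from circuits}\label{volumes}

In this section the sets $Q(b)$ are assumed to be bounded. Their volume $V(b)$ is then piecewise polynomial in $b$.

\begin{theorem}\label{main}
Let $V(b)>0$.
\begin{enumerate}[label=(\alph*)]
\item The covariance matrix of the uniform measure on $Q(b)$ is a nonnegative combination of the matrices $v\otimes v$, where $v$ spans a line of $\mA$.
\item If $V$ is smooth near $b$, then $-\nabla^2\log V(b)$ is a nonnegative combination of the matrices $\gamma\otimes\gamma$, where $\gamma$ is a circuit.
\end{enumerate}
\end{theorem}

Both parts will follow from a statement about Gaussian measures. For the next two results $\mA$ is any finite list of functionals on a Euclidean space, not necessarily spanning. For a nonempty polyhedron $K$ let $\mu_K$ be the probability measure on $K$ whose density with respect to Lebesgue measure on the affine hull is proportional to $e^{-|x|^2/2}$. For $\rho\in[0,\infty]^m$ put
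\[K(\rho)=\{x\mid |\ell_i(x)|\le\rho_i\text{ for all }i\},\qquad C(\rho)=\Cov(\mu_{K(\rho)}).\]

\begin{lemma}\label{continuous}
The function $C$ is continuous on the compact space $[0,\infty]^m$.
\end{lemma}
\begin{proof}
Let $\rho^j\to\rho$. Put $I=\{i\mid\rho_i=0\}$ and $W=\bigcap_{i\in I}\ker\ell_i$. Then $K(\rho)$ is a neighborhood of $0$ in $W$. The sets
\[B_j=\{w'\in W^\perp\mid |\ell_i(w')|\le\rho_i^j\text{ for }i\in I\}\]
shrink to $0$. For large $j$ the measure $\mu_{K(\rho^j)}$ is the product $\mu_W\times\mu_{B_j}$ conditioned on the event that $|\ell_i(w+w')|\le\rho^j_i$ for all $i\notin I$. If $w\in W$ is not on the relative boundary of $K(\rho)$, the indicator of this event converges to $\mathbf 1_{K(\rho)}(w)$ uniformly in $w'\in B_j$. Dominated convergence gives $C(\rho^j)\to C(\rho)$.
\end{proof}

\begin{proposition}\label{gaussian}
For every full-dimensional $\mA$-polyhedron $K$ the matrix $\Cov(\mu_K)$ is a convex combination of the projections $\Pi_W=\Cov(\mu_W)$ onto flats.
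\end{proposition}
\begin{proof}
Let $x$ and $x'$ be independent with law $\mu_K$, and put
\[u=\frac{x+x'}{\sqrt2},\qquad z=\frac{x-x'}{\sqrt2}.\]
Then $\Cov(\mu_K)=\bE(z\otimes z)$ and $|x|^2+|x'|^2=|u|^2+|z|^2$. For fixed $u$ the conditions $x,x'\in K$ say that $z\in K(\rho)$ for some $\rho$ depending on $u$. The conditional law of $z$ is $\mu_{K(\rho)}$. Thus $\Cov(\mu_K)$ is an average of matrices $C(\rho)$, and it suffices to prove the claim for these.

The same computation for $K(\rho)$, carried out in its linear span, gives
\begin{equation}\label{average}
C(\rho)=\bE\,C(\rho'(u)),\qquad \rho'(u)_i=\sqrt2\rho_i-|\ell_i(u)|.
\end{equation}
Here the support of $u$ is $\sqrt2K(\rho)$.

Let $\varphi$ be a linear functional on symmetric matrices. By Lemma~\ref{continuous} the function $\varphi\circ C$ attains its minimum on a nonempty closed set $M$. If $\rho\in M$, then~\eqref{average} and continuity show that $\rho'(u)\in M$ for all $u\in\sqrt2K(\rho)$. Taking $u=0$ gives $\sqrt2\rho\in M$. We iterate and pass to the limit to obtain a point of $M$ all of whose coordinates are $0$ or $\infty$. At such a point $C$ is the projection onto a flat.

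Hence $\varphi(C(\rho))\ge\min_W\varphi(\Pi_W)$ for all $\rho$ and all $\varphi$. The separation theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The two cones of matrices in the statement are finitely generated, hence closed. We identify $\bR^n$ with $L$ and give it the scalar product of $\bR^m$. This only multiplies $V$ by a constant.

By Proposition~\ref{gaussian} and Lemma~\ref{binet}, the matrix $\varepsilon^{-2}\Cov(\mu_{\varepsilon Q(b)})$ lies in the cone described in part (a). As $\varepsilon\to0$ it tends to the covariance of the uniform measure on $Q(b)$. This proves (a).

For part (b) choose $\varepsilon,\eta>0$. On $L\times\bR^m$ consider the functionals $x_i-y_i$, the polyhedron $K=\{(x,y)\mid x_i\le y_i\text{ for all }i\}$ and the function
\[E_b(x,y)=\eta|x|^2+\varepsilon^{-1}|y-b|^2.\]
Put $F(b)=\int_Ke^{-E_b/2}$. Differentiating under the integral, we get
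\begin{equation}\label{hessian}
-\nabla^2\log F=\varepsilon^{-1}\mathrm{Id}-\varepsilon^{-2}\Cov(y),
\end{equation}
where $(x,y)$ has density proportional to $e^{-E_b/2}$ on $K$. After a translation, Proposition~\ref{gaussian} applies to this measure, with the squared norm $E_0$.

The flats are $W_S=\{x_i=y_i\text{ for }i\in S\}$, where $S\subset\{1,\dots,m\}$. Formula~\eqref{hessian} also holds with $W_S$ in place of $K$. In that case the integral is a constant multiple of $e^{-q_S(b)/2}$, where
\[q_S(b)=\min_{x\in L}\Big(\eta|x|^2+\varepsilon^{-1}\sum_{i\in S}(x_i-b_i)^2\Big).\]
The right side of~\eqref{hessian} is an affine function of the covariance. Therefore $-\nabla^2\log F$ is a convex combination of the quadratic forms $q_S$.

Let $\eta\to0$. Then $\varepsilon q_S$ tends to the squared distance to $L+\bR^{S^c}$. The matrix of this form is the projection onto $L^\perp\cap\bR^S$, which lies in the cone described in part (b) by Lemma~\ref{binet}. Since $V$ has polynomial growth, $F$ converges together with its derivatives to
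\[F_\varepsilon(b)=\int_{\bR^m}V(y)e^{-|y-b|^2/2\varepsilon}\,dy.\]
So $-\nabla^2\log F_\varepsilon(b)$ lies in the same cone. Finally, as $\varepsilon\to0$ the function $(2\pi\varepsilon)^{-m/2}F_\varepsilon$ and its derivatives at $b$ converge to those of $V$, because $V$ is smooth near $b$.
\end{proof}

\begin{example}
The trapezoid $x_1,x_2\ge0$, $c\le x_1+x_2\le a$ has area $V=(a^2-c^2)/2$ for $0<c<a$. Modulo translations its three circuits are the functionals $da$, $dc$ and $da-dc$. Although $V$ has the factor $a+c$, which is not a circuit, we have
\[-\nabla^2\log V=\frac{2\,da^2+2\,dc^2}{(a+c)^2}+\frac{4ac}{(a^2-c^2)^2}\,(da-dc)^2.\]
\end{example}

\begin{remark}
Let the $\ell_i$ be the primitive facet normals of a simple lattice polytope $Q(b)$, $n\ge2$. On its toric variety consider the invariant prime divisors $D_i$, the ample class $H=\sum b_iD_i$ and a class $E=\sum e_iD_i$ with $H^{n-1}E=0$. Since $H^n=n!\,V(b)$, part (b) reads
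\[-n(n-1)\frac{H^{n-2}E^2}{H^n}=\sum_\gamma c_\gamma(\gamma,e)^2\]
with $c_\gamma\ge0$ independent of $E$. The Hodge index theorem asserts that the left side is nonnegative.
\end{remark}

\section{Log-concavity for lattice points}\label{lattice}

We fix $\mA$ and $\pi$ as in Subsection~\ref{latticepoints}.

\begin{theorem}\label{main2}
\hfill
\begin{enumerate}[label=(\alph*)]
\item A pair $(v,w)$ splits if and only if
\begin{equation}\label{rhombus}
N_Q(b)\,N_Q(b+v+w)\le N_Q(b+v)\,N_Q(b+w)
\end{equation}
for all $\mA$-polyhedra $Q$ and all $b\in\Lambda$.
\item There is a finite set $\Delta\subset\Lambda$ such that every $z\in\Lambda$ can be written as $v+w$, where $(v,w)$ splits and $w-v\in\Delta$.
\item There is an integer $D>0$ such that for every $\mA$-polyhedron $Q$ the function $N_Q$ is log-concave on every coset of $D\Lambda$.
\end{enumerate}
\end{theorem}

We first prove the inequality, then construct splitting pairs, and finally pass from pairs of points to arbitrary convex combinations.

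\begin{proposition}\label{doubling}
If $(v,w)$ splits, then~\eqref{rhombus} holds.
\end{proposition}
\begin{proof}
Only finitely many points occur in~\eqref{rhombus}, so we may intersect $Q$ with a large bounded $\mA$-polyhedron. We then argue by induction on the size of the finite set $S=Q\cap\bZ^n$. The empty case is trivial. For $T\subset\bZ^n$ write $T(c)=T\cap\pi^{-1}(c)$.

Let $u$ range over the lattice points with $\pi(u)=2b+v+w$, and put $S_u=S\cap(u-S)$. Sorting pairs of points by their sum gives
\begin{equation}\label{sums}
\begin{aligned}
|S(b)|\,|S(b+v+w)|&=\sum_u|S_u(b)|,\\
|S(b+v)|\,|S(b+w)|&=\sum_u|S_u(b+v)|.
\end{aligned}
\end{equation}
The set $S_u$ consists of the lattice points of the $\mA$-polyhedron $Q\cap(u-Q)$. The reflection $x\mapsto u-x$ exchanges $S_u(b)$ with $S_u(b+v+w)$ and $S_u(b+v)$ with $S_u(b+w)$. Thus~\eqref{rhombus} for $S_u$ is equivalent to
\begin{equation}\label{termwise}
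|S_u(b)|\le|S_u(b+v)|.
\end{equation}
By induction this holds whenever $S_u\ne S$. If $S_u\ne S$ for all $u$, we are done by~\eqref{sums}.

Otherwise $S_u=S$ for exactly one $u$, since a nonempty finite set has at most one center of symmetry. Put $\alpha=|S(b)|=|S(b+v+w)|$ and $\beta=|S(b+v)|=|S(b+w)|$. Removing this $u$ from both sums in~\eqref{sums}, we obtain
\[\alpha^2-\alpha\le\beta^2-\beta.\]
Hence $\alpha\le\beta$ unless $\alpha=1$ and $\beta=0$. In that case take $p\in S(b)$ and $p'\in S(b+v+w)$. Since $(v,w)$ splits, there is a lattice point $y\sqsubseteq p'-p$ with $\pi(y)=v$. Then $p+y\in S(b+v)$, which contradicts $\beta=0$.
\end{proof}

A \emph{sign cone} is a cone obtained by imposing, for every $i$, one of the conditions $\ell_i\ge0$, $\ell_i\le0$, $\ell_i=0$. Sign cones are pointed, they cover $\bR^n$, and their faces are sign cones. If $y$ and $x-y$ lie in a common sign cone, then $y\sqsubseteq x$. For a sign cone $\sigma$ and $z\in\bR^r$ put $\sigma(z)=\sigma\cap\pi^{-1}(z)$.

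Choose a complete rational simplicial fan $\Sigma$ in $\bR^r$ such that each of its cones lies in a coordinate orthant and each $\pi(\sigma)$ is a union of its cones. On every ray of $\Sigma$ choose a nonzero $e\in\Lambda$ so divisible that the vertices of all polyhedra $\sigma(e)$ are lattice points. Every $z\in\bR^r$ has a unique expansion $z=\sum z_ee$ in which $z_e\ge0$ and the vectors $e$ with $z_e>0$ span a cone of $\Sigma$.

The next lemma combines the additivity of fibers over a chamber~\cite{BS} with the Carath\'eodory argument that proves normality of dilated polytopes~\cite{EW}.

\begin{lemma}\label{peeling}
Let $z\in\Lambda$ and $v=\sum k_ee$, where the $k_e$ are nonnegative integers and $z_e\ge k_e+n$ whenever $k_e>0$. Then $(v,z-v)$ splits.
\end{lemma}
\begin{proof}
Let $x$ be a lattice point with $\pi(x)=z$, and let $\sigma$ be a sign cone containing $x$. We claim that if $z_e\ge n$, then $x-p\in\sigma$ for some vertex $p$ of $\sigma(e)$.

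A vertex of $\sigma(z)$ lies in a face $\sigma'$ of $\sigma$ on whose span $\pi$ is injective. The cone $\pi(\sigma')$ contains $z$ and is a union of cones of $\Sigma$. Hence it contains both $z_ee$ and $z-z_ee$, and the vertex lies in $\sigma(z_ee)+\sigma(z-z_ee)$. This Minkowski sum is convex and is stable under adding vectors of $\sigma(0)$, so it contains all of $\sigma(z)$. Thus $x=x'+x''$ with $x'\in\sigma(z_ee)$ and $x''\in\sigma$.

By Carath\'eodory's theorem, $x'$ is a nonnegative combination of at most $n$ vectors, each of which is a vertex of $\sigma(e)$ or an element of $\sigma(0)$. Applying $\pi$ shows that the coefficients of the vertices add up to $z_e\ge n$. So some vertex $p$ has coefficient at least $1$, and $x-p\in\sigma$. This proves the claim.

Now replace $x$ by $x-p$ and $z$ by $z-e$, and repeat until each $e$ has been used $k_e$ times. The sum $y$ of the subtracted vertices is a lattice point with $\pi(y)=v$. Both $y$ and $x-y$ lie in $\sigma$, so $y\sqsubseteq x$.
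\end{proof}

Choose an integer $D_1>0$ such that $v_e\in n\bZ$ for all $v\in D_1\Lambda$ and all $e$.

\begin{cor}\label{lines}
For $b\in\Lambda$ and $v\in D_1\Lambda$ the sequence $a_j=N_Q(b+jv)$ is log-concave and has no internal zeros.
\end{cor}
\begin{proof}
By Lemma~\ref{peeling} the pair $(v,kv)$ splits for every $k\ge1$. Proposition~\ref{doubling} gives $a_ia_{j+1}\le a_{i+1}a_j$ for all $i<j$, and this implies both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
One direction of part (a) is Proposition~\ref{doubling}. Conversely, suppose that $x$ shows that $(v,w)$ does not split. The set $Q=\{y\mid y\sqsubseteq x\}$ is a bounded $\mA$-polyhedron containing $0$ and $x$, and $N_Q(v)=0$. So~\eqref{rhombus} fails at $b=0$.

For part (b) put $k_e=\lfloor z_e/2\rfloor$ if $z_e\ge2n$ and $k_e=0$ otherwise. Let $v=\sum k_ee$ and $w=z-v$. This pair splits by Lemma~\ref{peeling}. All coefficients in $w-v=\sum(z_e-2k_e)e$ lie in $[0,2n)$, so $w-v$ takes finitely many values.

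For part (c) we first choose $D$. Put $R=2r\max|e|$ and let $T$ be the set of points of $\Lambda$ of norm at most $R$. The probability distributions on $T$ with mean zero form a rational polytope $\mathcal P$. For each vertex of $\mathcal P$ list its support as $z_1,\dots,z_k$, let $s_1,\dots,s_k$ be the probabilities, and form the partial barycenters
\[c_j=\frac{s_1z_1+\dots+s_jz_j}{s_1+\dots+s_j}.\]
These are finitely many rational points. Let $D\ge n$ be a multiple of $D_1$ such that all $Dc_j$ lie in $D_1\Lambda$.

Put $f=\log N_Q$. Consider a convex combination $b=\sum t_ib_i$ with $b\in\Lambda$ and $b_i\in b+D\Lambda$. We must show that $f(b)\ge\sum t_if(b_i)$, and we may assume that all $f(b_i)$ are finite. The weights representing $b$ form a rational polytope and the inequality is linear in the weights, so we may take them rational. After repeating points, we may take them all equal.

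Suppose that some difference $z=b_j-b_i$ has a coefficient $z_e\ge2D$. Put $v=De$ and replace $b_i,b_j$ by $b_i+v,b_j-v$. This preserves the mean and the coset. It does not decrease $\sum f(b_i)$, by Lemma~\ref{peeling} and Proposition~\ref{doubling}. The vectors $v$ and $z-2v$ lie in a common orthant, so the nonnegative integer $\sum|b_i|^2$ decreases by
\[2(v,z-v)\ge2|v|^2>0.\]
Hence the process stops. At that point all differences have norm at most $DR$. As the mean is $b$, every $b_i$ lies in $b+DT$.

The distribution of the points $(b_i-b)/D$ now belongs to $\mathcal P$. It therefore suffices to prove $f(b)\ge\sum s_jf(b+Dz_j)$ for each vertex of $\mathcal P$. For $j\ge2$ the point $b+Dc_j$ lies on the segment between $b+Dc_{j-1}$ and $b+Dz_j$, and all three points belong to $b+D_1\Lambda$. Corollary~\ref{lines} gives
\[(s_1+\dots+s_j)f(b+Dc_j)\ge(s_1+\dots+s_{j-1})f(b+Dc_{j-1})+s_jf(b+Dz_j).\]
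Since $c_1=z_1$ and $c_k=0$, induction on $j$ gives the required inequality.
\end{proof}

The induction in Proposition~\ref{doubling} also gives a lattice version of Theorem~\ref{main}(a). The $\sqsubseteq$-minimal elements of $\bZ^n\setminus\{0\}$ form a finite set, the \emph{Graver basis} of $\mA$.

\begin{proposition}\label{graver}
Let $S\ne\varnothing$ be the set of lattice points of a bounded $\mA$-polyhedron. The covariance matrix $\Cov(S)$ of the uniform measure on $S$ is a nonnegative combination of matrices $g\otimes g$ with $g$ in the Graver basis.
\end{proposition}
\begin{proof}
The case $|S|=1$ is trivial. If $S=\{p,p'\}$, then $p'-p$ is in the Graver basis and the claim holds. Let $|S|\ge3$, and let $x,x'$ be independent and uniform on $S$. Given $x+x'=u$, the point $x$ is uniform on $S_u=S\cap(u-S)$ with mean $u/2$. Therefore
\[\Cov(S)=\tfrac12\,\bE\,(x-x')\otimes(x-x')=\sum_{u\in S+S}\frac{2|S_u|}{|S|^2}\Cov(S_u).\]
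At most one $S_u$ equals $S$, and its coefficient is $2/|S|<1$. We move that term to the left and apply induction to the others.
\end{proof}

\section{Hibi varieties and flag varieties}\label{flags}

We begin with Hibi varieties. Let $P$ be a finite poset with a set $M$ of marked elements that contains all minimal and maximal elements. A marked order polytope consists of the monotone functions $x\in\bR^P$ with prescribed integer values on $M$. Order polytopes and Gelfand--Tsetlin polytopes are of this form. So are the polytopes of the components of the degenerations in~\cite{FM}.

\begin{cor}\label{hibi}
Let $x$ be a uniformly random point, or a uniformly random lattice point, of a nonempty marked order polytope. Then
\[\Cov(x)=\sum_{S\subset P\setminus M}c_S\,\mathbf 1_S\otimes\mathbf 1_S,\qquad c_S\ge0.\]
In particular, $d(p,q)=\Var(x_p-x_q)$ is a pseudometric on $P$ that embeds isometrically into $\ell^1$.
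\end{cor}
\begin{proof}
After marking any constant coordinates, the polytope is full-dimensional in $\bR^{P\setminus M}$. Let $\mA$ consist of the functionals $\pm x_p$ and $x_p-x_q$. Its lines are spanned by vectors $\mathbf 1_S$. If a lattice vector $y$ has a positive maximum, attained exactly on $S$, then $\mathbf 1_S\sqsubseteq y$. Hence the Graver basis consists of vectors $\pm\mathbf 1_S$. The formula follows from Theorem~\ref{main}(a) and Proposition~\ref{graver}. It gives $d(p,q)=\sum_Sc_S|\mathbf 1_S(p)-\mathbf 1_S(q)|$.
\end{proof}

The triangle inequality for $d$ says that $\Cov(x_q-x_p,x_{q'}-x_p)\ge0$. This is the covariance form of Shepp's XYZ inequality~\cite{Sh}. The corollary shows that $d$ satisfies every linear inequality valid for cut metrics.

\begin{example}
Let the marking vary. That is, take the functionals $x_p$ and $x_p-x_q$ on $\bR^P$ and let $\pi$ be the restriction to $M$. If $\pi(x)=2v$, then $\lfloor x/2\rfloor\sqsubseteq x$ and $\pi(\lfloor x/2\rfloor)=v$. So every pair $(v,v)$ splits, and the number of lattice points is log-concave along every line of markings. This case is also covered by the rounding method of~\cite{KL,HKS}.
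\end{example}

We now turn to flag varieties of arbitrary type.

\begin{theorem}\label{mainflags}
For every complex semisimple Lie algebra $\fg$ there are an integer $D>0$ and a finite set $\Delta\subset X$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each of the functions (i)--(iii) of Theorem~\ref{cones} is log-concave on every coset of $D\Lambda$. In particular, for all $\la,\mu,\nu\in X$ and $\alpha,\beta,\delta\in DX$,
\[c_{\la-\alpha,\,\mu-\beta}^{\nu-\delta}\;c_{\la+\alpha,\,\mu+\beta}^{\nu+\delta}\le\big(c_{\la\mu}^\nu\big)^2.\]
\item If $\la$ and $\mu$ are dominant and $\mu-\la\in2DX$, then $V_\la\otimes V_\mu$ embeds into $V_{(\la+\mu)/2}\otimes V_{(\la+\mu)/2}$.
\item For all dominant $\la,\mu$ there are dominant $\la',\mu'$ with $\la'+\mu'=\la+\mu$ and $\mu'-\la'\in\Delta$ such that $V_\la\otimes V_\mu$ embeds into $V_{\la'}\otimes V_{\mu'}$.
\end{enumerate}
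\end{theorem}
\begin{proof}
Let $C$ be a cone from Theorem~\ref{cones}. Take for $\mA$ the functionals defining $C$ together with the coordinates, and for $\pi$ the projection to $\Lambda$. Theorem~\ref{main2}(c) applies to $N_C$. There are finitely many choices of $\mathfrak l$ and $\tau$, so a common multiple of the resulting integers proves part (a).

For part (b) apply (a) to the triples $(\la,\mu,\nu)$ and $(\mu,\la,\nu)$, which have the same multiplicity. We get $c_{\la\mu}^\nu\le c_{(\la+\mu)/2,(\la+\mu)/2}^\nu$ for every $\nu$.

For part (c) let $C$ be the cone in case (i). For $\kappa,\nu\in X$ consider
\[Q_{\kappa,\nu}=\{(\xi,t)\in X_\bR\times\bR^k\mid(\xi,\kappa-\xi,\nu,t)\in C\}.\]
These are $\mA'$-polyhedra for a single list $\mA'$ that does not depend on $\kappa$ and $\nu$. With $\pi(\xi,t)=\xi$ the counting function is $N(\xi)=c_{\xi,\kappa-\xi}^\nu$, and $N(\xi)=N(\kappa-\xi)$.

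Let $\Delta$ be given by Theorem~\ref{main2}(b). Put $\kappa=\la+\mu$ and write $\mu-\la=v+w$, where $(v,w)$ splits and $w-v\in\Delta$. The weights $\la'=\la+v$ and $\mu'=\la+w$ have sum $\kappa$ and do not depend on $\nu$. Inequality~\eqref{rhombus} at $b=\la$ reads
\[\big(c_{\la\mu}^\nu\big)^2=N(\la)N(\mu)\le N(\la')N(\mu')=\big(c_{\la'\mu'}^\nu\big)^2.\]
For $\nu=\kappa$ the left side is $1$, so $\la'$ and $\mu'$ are dominant. The inequalities for all $\nu$ give the embedding.
\end{proof}

\begin{remark}
In type A, part (b) holds whenever $(\la+\mu)/2$ is integral, by~\cite{LPP}. Part (a) does need $D>1$. For $\la=(3^k,2^k,1^k)$ and $\nu=(4^k,3^{2k},2^k)$ it is shown in~\cite{CDW} that $c_{\la\la}^\nu=\binom{k+2}2$ and $c_{2\la,2\la}^{2\nu}=\binom{k+5}5$. For large $k$ the second number exceeds the square of the first. It would be interesting to know how the least admissible $D$ grows with the rank.
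\end{remark}

\begin{remark}
The proof of part (a) applies to every multigraded algebra with finite-dimensional components that degenerates, compatibly with the grading, to a normal affine semigroup algebra. It uses a single convex polyhedral cone. A semitoric degeneration in general supplies only a complex of cones, so we obtain no statement for arbitrary branching problems, such as Kronecker or plethysm coefficients. We do not know whether these are also log-concave on the cosets of a sublattice of finite index.
\end{remark}

\end{document}
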